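\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\trace}{\mathrm{trace}}
\newcommand{\cet}{c_{\mathrm{et}}}
\newcommand{\Frob}{\mathrm{F}}
\newcommand{\barF}{\bar{\mathrm{F}}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
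\newcommand{\cW}{\mathcal{W}}
\newcommand{\Sym}{\mathfrak{S}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title{Symplectic $L$-functions mod squares, by stationary phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abdurrahman and Venkatesh expressed the square class of the central value of an unramified symplectic $L$-function over a function field as the integral of an \'etale Chern class. We give a short proof of their formula, which needs none of their hypotheses on the monodromy or their congruence conditions. A linear system of spectral curves reduces the problem to quaternion monodromy. That case follows by comparing the two ends of a Fourier transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to give a direct proof of the main theorem of Abdurrahman and Venkatesh \cite{AV}, which decides when the central value of a symplectic $L$-function is a square.

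Let $k$ be a finite field of odd order $q$, and $X$ a smooth, projective, geometrically connected curve over $k$. Let $\ell$ be a finite field of characteristic prime to $2q$, with a chosen element $\sqrt q$, and let $\rho:\pi_1(X)\to\Sp_{2r}(\ell)$ be continuous. The cup product makes $H^1=H^1(X_{\bar k},\rho)$ a quadratic space. If $\Frob$ is the geometric Frobenius, then $\barF=\Frob/\sqrt q$ is an isometry of it. Writing $\sn$ for the spinor norm, we put
\[
L^*(X,\rho)=\sn(\barF\mid H^1)\cdot\det(\barF\mid H^0)\ \in\ \ell^\times/2:=\ell^\times/(\ell^\times)^2 .
\]
When $H^0=0$, this is the invariant $L^*$ of \cite[\S3.3]{AV}, and the central value is $L(X,\rho,1/\sqrt q)=\det(1-\barF\mid H^1)$.

\begin{quote}
{\bf Theorem} (Theorem \ref{main} below). For every such $(X,\rho)$,
\[
L^*(X,\rho)=\trace_X(\rho^*\cet).
\]
If $H^0=0$ and the central value is nonzero, then the central value lies in this square class.
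\end{quote}

Here $\trace_X$ is the isomorphism $H^3(X,\ell^\times/2)\simeq\ell^\times/2$, and $\cet$ is Soul\'e's class \cite{Soule}, defined as follows. A representation of a finite group $G$ over $\ell$ is an equivariant vector bundle on $\Spec\ell$. Its second Chern class modulo $2$ lies in
\begin{equation}\label{kunneth}
H^4(G\times\Gal_\ell,\Z/2)=H^4(G,\Z/2)\ \oplus\ H^3(G,\Z/2)\otimes H^1(\Gal_\ell,\Z/2),
\end{equation}
and $\cet\in H^3(G,\ell^\times/2)$ is its second component. In the theorem we take the standard representation of $\Sp_{2r}(\ell)$.

Theorem 3.1 of \cite{AV} is this statement under further assumptions: $\rho$ is geometrically surjective, $\#\ell\equiv\pm1$ and $q\equiv1$ modulo $8$, $q$ is a square in the prime field of $\ell$, and $q$ is prime to $\#\Sp_{2r}(\ell)$. Its authors expected that most or all of these could be removed. We keep only that $q$ is odd, which is needed to define $\trace_X$.

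\subsection{The strategy of the proof}
Twice we place $H^1$ in a family over a base that has very few double covers.

\begin{itemize}
\item[(A)] Any two \'etale covers of $X$ of the same degree are normalizations of nodal curves in one family, parametrized by an affine space. An affine space has only constant double covers, so the two covers have the same $L^*$. We may therefore pass to a subgroup of odd index in $\Sp_{2r}(\ell)$. This leaves the case where $\rho$ takes values in a generalized quaternion subgroup of $\SL_2(\ell)$.
\item[(B)] In that case $\rho$ is induced from a character $\chi$ of a double cover $Y\to X$. We twist $\chi$ by the Artin--Schreier sheaf of $tg$, where $g$ is an anti-invariant function on $Y$. The twist is still symplectic, so its cohomology is an orthogonal local system on the line $t\neq0$. One quadratic character attached to this local system gives $L^*$ near $t=0$. Near $t=\infty$, it is read off from $\chi$ at the critical points of $g$.
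\end{itemize}

Step (B) also explains the right-hand side of the formula. Modulo $2$, the critical divisor of $g$ represents the $2$-torsion line bundle that defines $Y$, and the Chern class evaluates a quadratic character on that line bundle.

\subsection{Discussion}

\subsubsection{The original proof}
The argument of \cite{AV} begins with a formula for Reidemeister torsion of $3$-manifolds, proved by bordism and the $K$-theory of number fields. Irreducibility of Hurwitz spaces in large genus then gives the arithmetic formula up to a Dirichlet character. That character is controlled by compatible systems on slices of Hilbert--Siegel modular varieties, using a big monodromy theorem and the Riemann hypothesis. None of these ingredients appears here. In particular, we neither use nor reprove the theorem on $3$-manifolds.

We do take three ideas from \cite{AV}. One is to regard the spinor norm as a quadratic character on the base of a family (\S5.2 there, in a setup credited to Sawin). Another is to pass to covers of odd degree, done in \S5.4 there for certain cyclic covers by means of $\varepsilon$-factors. The third is the evaluation of the Chern class on a $2$-torsion line bundle, which Appendix D there carries out for the quaternion group of order $8$; our Lemma \ref{point} adapts that calculation. The nonvanishing of $\cet$ is also in \cite[\S2.7]{AV}, with a different proof. No result of \cite{AV} is assumed below.

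\subsubsection{Root numbers}
The model for (B) is Laumon's proof of the product formula for $\varepsilon$-factors \cite{Laumon}, which compares the determinant of a Fourier transform at $0$ and at $\infty$. For spinor norms there is a new obstacle. The additive character forces us to enlarge $\ell$, and this can destroy the square class. We recover it from the fact that the Frobenius of $\ell$ acts on the family as a dilation of $t$.

The pattern of reducing a characteristic class formula to two-dimensional induced representations follows Deligne's treatment of orthogonal root numbers \cite{Deligne}. Stationary phase is also applied to symplectic local systems in the recent preprint \cite{Sig}, to compute determinants of intersection pairings.

\subsubsection{What we quote}
We use the standard theory of \'etale cohomology and of $\pi_1$, and the Chebotarev density theorem. Beyond that we quote three results, each stated where it is used: Zassenhaus' formula (\S\ref{statement}), the divisibility of the canonical class by $2$ (\S\ref{chernpoint}), and the simplest case of Laumon's stationary phase formula (\S\ref{infty}).

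\subsection{Notation}
The characteristics of $k$ and $\ell$ are $p$ and $\ell_0$. We write $\Lambda$ for an algebraic closure of $\ell$, and $\phi$ for its automorphism $z\mapsto z^{\#\ell}$. The groups $\ell^\times/2$, $\Z/2$ and $\{\pm1\}$ are identified with one another. The geometric Euler characteristic of a curve $C$ is $e(C)$. The unramified character sending geometric Frobenius to $u$ is $u^{\deg}$. The linear algebra we need is in Appendix \ref{app}.

\section{The two invariants}

\subsection{Setup}\label{setup}
From now on smooth projective curves over $k$ may be disconnected. We write $V$ for a local system of symplectic $\ell$-vector spaces.

Let $\ell(\frac12)$ be the sheaf $(1/\sqrt q)^{\deg}$ on $\Spec k$, and fix an isomorphism $\ell(\frac12)^{\otimes2}\simeq\ell(1)$. Put
\[
\HH^i(X)=\HH^i(X,V)=H^i(X_{\bar k},V(\tfrac12)).
\]
Frobenius acts on these groups by $\barF$, and Poincar\'e duality gives an invariant, perfect, symmetric $\ell$-valued pairing on $\HH^1$. We define $L^*(X,V)$ as above. We let $\cet(X,V)$ be the sum, over the components of $X$, of the traces of the pullback of $\cet$.

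Both invariants are multiplicative in disjoint unions. The trace commutes with pushforward along a finite \'etale map $f:X'\to X$. So if $f$ has degree $d$, then
\begin{equation}\label{cdegree}
\cet(X',f^*V)=\cet(X,V)^d .
\end{equation}
Extending $k$ by degree $m$, with $(\sqrt q)^m$ as the new square root, replaces $\barF$ by $\barF^m$. Hence \emph{neither invariant changes under an extension of $k$ of odd degree}.

We will twice use the following remark. If $\Sigma$ is a finite \'etale $k$-scheme and $V$ is a symplectic local system on it, then
\begin{equation}\label{finite}
\det \HH^0(\Sigma,V)\ \text{ takes values in }(\ell^\times)^2 .
\end{equation}
Indeed, $H^0(\Sigma_{\bar k},V)$ is symplectic, so it has trivial determinant and even dimension.

\subsection{The main theorem}\label{statement}

\begin{Theorem}\label{main}
Let $X$ be a smooth, projective, geometrically connected curve over $k$, and $V$ a symplectic local system on $X$. Then
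\[
L^*(X,V)=\cet(X,V).
\]
If $\HH^0=0$ and $\det(1-\barF\mid\HH^1)\ne0$, then this determinant has square class $\cet(X,V)$.
\end{Theorem}

The second assertion follows from the first. By Zassenhaus \cite{Zassenhaus}, an isometry $A$ without eigenvalue $-1$ has spinor norm $\det\frac{1+A}{2}$. Here $\dim\HH^1=-2r\,e(X)$ is even, so $\det(1-\barF)$ has square class $\sn(-\barF)$. This is $L^*(X,V)$ formed with $-\sqrt q$ in place of $\sqrt q$, and $\cet(X,V)$ does not involve that choice.

\subsection{The Chern class on a Sylow subgroup}\label{sylow}
Choose the sign $\varepsilon=\pm1$ so that
\[
a:=\varepsilon\cdot\#\ell\equiv1\pmod 4 .
\]
Let $T\subset\SL_2$ be the torus of matrices $\left(\begin{smallmatrix}u&v\\-v&u\end{smallmatrix}\right)$, and let $\chi:T(\Lambda)\simeq\Lambda^\times$ be the character $u+v\sqrt{-1}$. Since $\phi(\sqrt{-1})=\varepsilon\sqrt{-1}$, we have
\begin{equation}\label{phiT}
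\phi(h)=h^a\qquad(h\in T(\Lambda)).
\end{equation}
Thus $T(\ell)$ is cyclic of order $|a-1|$. Let $Q_0$ be its Sylow $2$-subgroup. Choose a matrix $\left(\begin{smallmatrix}u&v\\v&-u\end{smallmatrix}\right)\in\SL_2(\ell)$. It inverts $T$ and has square $-1$, so with $Q_0$ it generates a generalized quaternion group $Q$. The order $N$ of $Q$ is the $2$-part of $a^2-1$. Hence $Q$ is a Sylow $2$-subgroup of $\SL_2(\ell)$.

Let $\alpha:Q\to\Z/2$ be the character with kernel $Q_0$, and let $\beta:Q\to\Z/2$ be a character that is nonzero on $Q_0$.

Recall that $Q$ embeds in $\mathrm{SU}(2)$, and so acts freely on $S^3$. Its integral homology in degrees $1,2,3$ is $(\Z/2)^2$, $0$, $\Z/N$. In degrees $\le3$, its mod $2$ cohomology is that of the closed manifold $S^3/Q$.

\begin{Lemma}\label{Q}
Every class in $H^2(Q,\Z/2)$ is the square of a class of degree $1$. Moreover $\alpha^3=0$ and $\cet|_Q=\alpha^2\beta$.
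\end{Lemma}

\begin{proof}
No nonzero character $Q\to\Z/2$ lifts to $\Z/4$. So squaring $H^1\to H^2$ is injective, and it is bijective by Poincar\'e duality.

The adjoint representation of $\mathrm{SU}(2)$ has trivial Stiefel--Whitney classes, as $B\mathrm{SU}(2)$ is $3$-connected. On $Q$ it is the sum of the line $\alpha$ and a plane. The plane has total class $(1+\alpha)^{-1}$, which forces $\alpha^3=0$. Since $\alpha^2\ne0$, duality shows that $\alpha^2\beta$ is the unique nonzero class in $H^3(Q,\Z/2)$.

It remains to prove $\cet|_Q\neq0$. The cohomology of $\Gal_\ell$ with coefficients in $\Z_2(2)$ is $\Z/N$ in degree $1$ and zero otherwise. As $H_2(Q,\Z)=0$, the slant product gives
\[
H^4(Q\times\Gal_\ell,\Z_2(2))\simeq\mathrm{Hom}\big(H_3(Q,\Z),H^1(\Gal_\ell,\Z_2(2))\big)\simeq\mathrm{Hom}(\Z/N,\Z/N).
\]
Consider the $2$-adic Chern class $c_2$ in this group. The action of $Q$ on $\A^2_\Lambda-\{0\}$ is free. The quotient is a smooth connected non-proper surface, so its $H^4$ vanishes. By the Gysin sequence, the image of $c_2$ generates $H^4(Q,\Z_2(2))\simeq\Z/N$. Thus $c_2$ has order $N$, and corresponds to an isomorphism $\Z/N\to\Z/N$. Its composite with the surjection $H^1(\Gal_\ell,\Z_2(2))\to H^1(\Gal_\ell,\Z/2)$ is nonzero, and this composite is evaluation of $\cet$ on $H_3(Q,\Z)$.
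\end{proof}

Next let $\Gamma=\SL_2(\ell)\wr\Sym_r\subset\Sp_{2r}(\ell)$ be the stabilizer of a decomposition into $r$ orthogonal planes. Let $\Gamma_1\subset\Gamma$ be the stabilizer of the first plane, with its projection $\pr_1:\Gamma_1\to\SL_2(\ell)$.

\begin{Lemma}\label{wreath}
The class $\cet|_\Gamma$ is the corestriction from $\Gamma_1$ of $\pr_1^*\cet$.
\end{Lemma}

\begin{proof}
The group $\SL_2(\ell)$ is generated by elements of odd order, and $H_2(Q,\Z)=0$. So $\SL_2(\ell)$ has no mod $2$ cohomology in degrees $1$ and $2$. By Hochschild--Serre, a class in $H^3(\Gamma,\Z/2)$ is then determined by its restrictions to $\SL_2(\ell)^r$ and to $\Sym_r$.

On $\SL_2(\ell)^r$ both classes are $\sum_i\pr_i^*\cet$, by the Whitney formula and the double coset formula. On $\Sym_r$ the corestriction vanishes, because $\pr_1$ is trivial on $\Sym_{r-1}$. The standard representation restricts to two copies of the permutation representation $\Pi$ of $\Sym_r$, so there $c_2=c_1(\Pi)^2$ modulo $2$. A square has no second component in \eqref{kunneth}.
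\end{proof}

\section{Proof of Theorem \ref{main}: reduction to two steps}

\subsection{The two steps}
We will prove the following statements.
\begin{itemize}
\item[-] (Step A, \S\ref{stepA}.) If $X$ is geometrically connected and $f:X'\to X$ is finite \'etale of degree $d$, then $L^*(X',f^*V)=L^*(X,V)^d$.
\item[-] (Step B, \S\ref{stepB}.) If $V$ is the rank $2$ local system attached to a $Q$-torsor on any smooth projective curve $X$, then $L^*(X,V)=\cet(X,V)$.
\end{itemize}

\subsection{Deduction of the theorem}
The $2$-part of $a^{2i}-1$ is $N$ times the $2$-part of $i$. So $\#\Sp_{2r}(\ell)$ has the same $2$-part as $N^r r!$, and the subgroup $P=Q\wr\Sym_r$ of $\Gamma$ has odd index in $\Sp_{2r}(\ell)$.

Divide the $\Sp_{2r}(\ell)$-torsor of $V$ by $P\cap\Gamma_1$ and by $P$. This gives finite \'etale maps
\[
X_1\xrightarrow{\ h\ }X'\xrightarrow{\ f\ }X
\]
with $\deg f$ odd. Through $\pr_1$ we get a $Q$-torsor on $X_1$. Its rank $2$ local system $V_1$ satisfies $h_*V_1=f^*V$, compatibly with the symplectic forms. In particular $\HH^i(X_1,V_1)=\HH^i(X',f^*V)$, compatibly with the pairings. Therefore
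\[
L^*(X,V)=L^*(X',f^*V)=L^*(X_1,V_1)=\cet(X_1,V_1)=\cet(X',f^*V)=\cet(X,V).
\]
The first equality is Step A, the third is Step B, the fourth is Lemma \ref{wreath}, and the last is \eqref{cdegree}. \qed

\section{Proof of Theorem \ref{main}: step (A)}\label{stepA}

We show that $L^*$ can be computed on a nodal degeneration. We then put $X'$ and the trivial cover into one family.

\subsection{Nodal fibers}\label{nodalsec}
Let $B$ be an affine space over $k$. Let $\mathcal C\to B$ be a flat projective family of geometrically connected curves, smooth over a dense open set $B^\circ$, and let $V$ be a symplectic local system on $\mathcal C$. The cohomology of the geometric generic fiber $C_{\bar\eta}$ defines a character
\[
\theta:\pi_1(B^\circ)\to\ell^\times/2,\qquad
\theta(\gamma)=\sn(\gamma\mid\HH^1(C_{\bar\eta}))\cdot\det(\gamma\mid\HH^0(C_{\bar\eta})).
\]
For $b\in B(k)$, let $D_b$ be the absolute Galois group of the fraction field of the henselization of $B$ at $b$.

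\begin{Lemma}\label{nodal}
Suppose the fiber $C=C_b$ is nodal, with normalization $\tilde C$. Then $\theta|_{D_b}$ factors through $\Gal_k$ and sends Frobenius to $L^*(\tilde C,V)$.
\end{Lemma}

\begin{proof}
As $C_{\bar k}$ is reduced, the specialization map $\pi_1(C_{\bar\eta})\to\pi_1(C_{\bar k})$ is surjective \cite[X, 2.4]{SGA1}. Hence $\HH^i(C)\to\HH^i(C_{\bar\eta})$ is bijective for $i=0$ and injective for $i=1$. These maps are $D_b$-equivariant. The trace map of a flat family of curves commutes with base change \cite[XVIII, 2.9]{SGA4}. So the pairing on $\HH^1(C_{\bar\eta})$ restricts on $\HH^1(C)$ to the pullback of the pairing on $\HH^1(\tilde C)$.

Let $\Sigma$ be the scheme of nodes, and $o$ the sign character of the two branches at each node. There is an exact sequence
\[
0\to\HH^0(C)\to\HH^0(\tilde C)\to\HH^0(\Sigma,V\otimes o)\to\HH^1(C)\to\HH^1(\tilde C)\to0 .
\]
The kernel $W$ of the last surjection is thus the radical of $\HH^1(C)$. From $e(C_{\bar\eta})=e(\tilde C)-2\deg\Sigma$, duality, and the sequence, we get
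\[
\dim\HH^1(C_{\bar\eta})=\dim\HH^1(\tilde C)+2\dim W .
\]
It follows that $\HH^1(C)=W^\perp$ and $W^\perp/W=\HH^1(\tilde C)$. By Lemma \ref{parabolic}, for $\gamma\in D_b$,
\[
\theta(\gamma)=\sn(\gamma\mid\HH^1(\tilde C))\cdot\det(\gamma\mid W)\cdot\det(\gamma\mid\HH^0(C)).
\]
By the exact sequence and \eqref{finite}, the last two factors multiply to $\det(\gamma\mid\HH^0(\tilde C))$ modulo squares.
\end{proof}

\subsection{Spectral curves}
Let $f:X'\to X$ be as in Step A, with $d\ge2$. We use the family of spectral curves of \cite{BNR}. Take a line bundle $\cM$ on $X$ of large degree, so that global sections of $\cM\otimes f_*\cO_{X'}$ and of each $\cM^i$ ($i\geq 1$) generate $1$-jets at every geometric point. Let $Z$ be the total space of $\cM$, with tautological section $\xi$. For $b$ in the affine space $B=\bigoplus_{i=1}^dH^0(X,\cM^i)$, define $C_b\subset Z$ by
\[
\xi^d+b_1\xi^{d-1}+\dots+b_d=0 .
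\]
The resulting family is finite and flat over $X\times B$, and we pull $V$ back to it. Its fibers are geometrically connected, since the direct image of $\cO_{C_b}$ on $X$ is $\bigoplus_{i=0}^{d-1}\cM^{-i}$.

\begin{Lemma}\label{spectral}
(i) The closed set $\Delta\subset B$ of singular fibers is irreducible, and $\Delta\neq B$.

(ii) After an extension of $k$ of odd degree, there are $b',b''\in B(k)$ with nodal fibers, whose normalizations are $X'$ and the trivial cover of $X$ of degree $d$.
\end{Lemma}

\begin{proof}
(i) Varying $b_{d-1}$ and $b_d$ gives the equation an arbitrary $1$-jet at any point $z\in Z$. So the pairs $(z,b)$ with $C_b$ singular at $z$ form an affine bundle over the surface $Z$, of codimension $3$ in $Z\times B$. Its image is $\Delta$.

(ii) \'Etale locally on $X$, a section $u\in H^0(X',f^*\cM)$ is a tuple $(u_1,\dots,u_d)$ of sections of $\cM$. The polynomial $\prod(\xi-u_i)$ defines a point of $B$. Its curve is nodal with normalization $X'$, unless somewhere three of the $u_i$ agree, or two agree to second order. At a given point of $X$, each of these events imposes two independent linear conditions on $u$. So a dense open set of $u$ will do. Such a set has points over every large extension of $k$. The same argument applies to the trivial cover.
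\end{proof}

\subsection{End of the argument}
Take $B^\circ=B-\Delta$. By Kummer theory, $\theta$ is the character of $\sqrt h$, for a squarefree polynomial $h$ on $B$ with no zeros outside $\Delta$.

Suppose $h$ is not constant. By Lemma \ref{spectral}(i), it vanishes on all of $\Delta$. In particular it vanishes at $b''$, whose fiber is connected and reducible. Being squarefree, $h$ is then not a square in the fraction field of the strict henselization at $b''$. This contradicts Lemma \ref{nodal}.

So $\theta$ comes from $\Gal_k$. By Lemma \ref{nodal} at $b'$ and at $b''$, its value on Frobenius is both $L^*(X',f^*V)$ and $L^*(X,V)^d$. This proves Step A. \qed

\section{Proof of Theorem \ref{main}: step (B)}\label{stepB}

We may assume $X$ is connected, so that $V$ is given by $\rho:\pi_1(X)\to Q$. Let $\pi:Y\to X$ be the \'etale double cover defined by $\alpha$; it may be split. Let $\sigma$ be its involution, and $\cN$ the line bundle of anti-invariant sections of $\pi_*\cO_Y$. The character $\chi$ of $Q_0$ gives a rank one local system on $Y$, and $V\otimes\Lambda=\pi_*\chi$.

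In \S\ref{morsesec} we choose a function $g$, and in \S\ref{chernpoint} we express $\cet(X,V)$ through its critical locus. In \S\ref{family} and \S\ref{kappasec} we attach to $g$ a quadratic character $\kappa$ on $\Gm$. We compute $\kappa$ near $\infty$ in \S\ref{infty} and near $0$ in \S\ref{zero}.

\subsection{A Morse function}\label{morsesec}
If $E$ is a reduced divisor on $X$, a section $g$ of $\cN(E)$ is an anti-invariant rational function on $Y$. Its differential $dg$ is a section of $\Omega_X\otimes\cN(2E)$, a line bundle of even degree.

\begin{Lemma}\label{morse}
After an extension of $k$ of odd degree that keeps $X$ connected, there are a reduced divisor $E\neq\emptyset$ and a section $g$ of $\cN(E)$ such that:
\begin{itemize}
\item[(i)] $g$ has a simple pole at every point of $\pi^{-1}E$;
\item[(ii)] the zero divisor of $dg$ is a single closed point $x\notin E$, with multiplicity one;
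\item[(iii)] $g$ takes distinct values at the geometric points of $\pi^{-1}x$.
\end{itemize}
\end{Lemma}

\begin{proof}
Regard $X$ as a curve over its field of constants $k'$. Take $E$ of large degree. By Riemann--Roch, the first three Laurent coefficients of $g\in B:=H^0(X,\cN(E))$ at any two geometric points of $X$ can be prescribed independently. In a local coordinate $z$, with $g=\sum g_iz^i$, we have
\[
dg=(g_1+2g_2z+\cdots)\,dz\ \text{ off }E,\qquad
dg=(-g_{-1}+g_1z^2+\cdots)\,\frac{dz}{z^2}\ \text{ on }E .
\]
A multiple zero of $dg$ off $E$ imposes two conditions at one moving point. So does a critical point $y\in Y$ with $g(y)=g(\sigma y)$, that is, with $g(y)=0$. Any other coincidence of critical values imposes three conditions at two moving points. So there is a dense open $B^\circ\subset B$ on which (i) holds, $dg$ has simple zeros, and the critical values are distinct.

The zeros of $dg$ form a finite \'etale cover of $B^\circ$. We show that its geometric monodromy is the full symmetric group, by the method of \cite{Harris}. The triples $(g,x_1,x_2)$, with $x_1\ne x_2$ zeros of $dg$, form a vector bundle over the complement of the diagonal in $X^2$. So the monodromy is doubly transitive. Next fix a geometric point of $E$, and take $g$ general subject to $g_{-1}=0$ there. Then $dg$ has a double zero at that point, and by the count above its other zeros are simple. The variety of pairs $(g,x_1)$ with $dg(x_1)=0$ is a vector bundle over $X$, hence smooth. The two sheets that meet at the double zero therefore form one local branch, and the local monodromy is a transposition. A doubly transitive group containing a transposition is the symmetric group.

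By Chebotarev, for every large $m$ some point of $B^\circ$ over the degree $m$ extension of $k'$ has Frobenius acting as a single cycle on the zeros. Take $m$ to be a large prime, and extend $k$ by degree $m$.
\end{proof}

Fix such $E$, $g$ and $x$. The degree $n=[k(x):k]$ is even.

\subsection{The Chern class and the critical point}\label{chernpoint}

\begin{Lemma}\label{point}
The point $x$ splits in $Y$. If $y$ is a point above it, then
\[
\cet(X,V)=\chi(\Frob_y)^{(a-1)/2}\in\{\pm1\}.
\]
\end{Lemma}

\begin{proof}
We use coefficients $\Z/2$ and omit $\rho^*$ from the notation. The canonical class of a smooth projective curve over a finite field is divisible by $2$ in its Picard group; this is the function field case of Hecke's theorem \cite[Ch.~XIII, \S12]{Weil}. Since $\cO(x)\simeq\Omega_X\otimes\cN(2E)$, the cycle class of $x$ in $H^2(X)$ is $c_1(\cN)$.

The bundle $\cN$ comes from the sign representation of $\Z/2$ over $k$. The first Chern class of that representation lies in $H^2(\Z/2\times\Gal_k)$. It is nonzero on $\Z/2$, since the sign has no square root. Hence $c_1(\cN)=\alpha^2+\alpha\tau$ for some $\tau\in H^1(\Gal_k)$.

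Let $\gamma\in H^1(Q)$. By Lemma \ref{Q}, $\alpha\gamma$ is the square of a class of degree $1$. On $X_{\bar k}$ such a square is the Chern class of a torsion line bundle, so it vanishes. As $H^3(X)=H^1(\Gal_k,H^2(X_{\bar k}))$, we get $\alpha\gamma\tau=0$. Therefore
\[
\gamma(\rho(\Frob_x))=\trace_X(c_1(\cN)\,\gamma)=\trace_X(\alpha^2\gamma).
\]
Now apply Lemma \ref{Q}. Taking $\gamma=\alpha$ shows that $\rho(\Frob_x)\in Q_0$, so $x$ splits. Taking $\gamma=\beta$ shows that $\cet(X,V)$ is trivial exactly when $\rho(\Frob_x)$ is a square in $Q_0$. This is the stated formula, because the order of the cyclic group $Q_0$ is the $2$-part of $a-1$.
\end{proof}

\subsection{The Fourier transform}\label{family}
Let $U=X-E$, and let $\tilde U\to U$ be the $Q$-torsor. Choose an injective homomorphism $\psi:\F_p\to T(\Lambda)\simeq\Lambda^\times$, and put
\[
\tilde Q=\psi(\F_p)\rtimes Q\subset\SL_2(\Lambda).
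\]
The cover $z^p-z=tg$ of $\tilde U\times\A^1$ is a $\tilde Q$-torsor over $U\times\A^1$. Here $\F_p$ translates $z$, and $Q$ acts on $z$, as it does on $g$, by the sign $(-1)^\alpha$. This torsor defines a symplectic local system of $\Lambda$-vector spaces
\[
\cV=\pi_*\big(\chi\otimes\cL_\psi(tg)\big)\quad\text{on }U\times\A^1,
\]
where $\cL_\psi$ denotes the Artin--Schreier sheaf. At $t=0$, the locus $z=0$ identifies $\cV$ with $V\otimes\Lambda$.

Let $[a]$ be the dilation $t\mapsto at$. By \eqref{phiT}, $\phi$ acts on $\tilde Q$ by fixing $Q$ and multiplying $\F_p$ by $a$. The automorphism $(t,z)\mapsto(at,az)$ of the torsor is equivariant for this action. Together with the action of $\phi$ on $\Lambda^2$, it gives a $\phi$-semilinear isometry $\cV\to[a]^*\cV$. At $t=0$ this isometry is $1\otimes\phi$.

Let $\pr:U\times\A^1\to\A^1$ be the projection, and put
\[
\cH=R^1\pr_!\,\cV(\tfrac12).
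\]
This sheaf has a symmetric pairing given by cup product, and it inherits a $\phi$-semilinear isometry
\[
\iota:\cH\to[a]^*\cH .
\]

\begin{Lemma}\label{lisse}
The sheaf $\cH$ has no sections with finite support. On $\Gm$ it is a local system of rank $4\deg E-2e(X)$, and its pairing is perfect there.
\end{Lemma}

\begin{proof}
The map $\pr$ is affine, so $R\pr_!\cV[2]$ lies in perverse degrees $\ge0$ \cite[4.1.2]{BBD}. Its lowest cohomology sheaf is $R^1\pr_!\cV$, in degree $-1$. This gives the first claim.

For $t\neq0$, the restriction $\cV_t$ is totally wild at each point of $E$, with Swan conductor $2$. So $H^0_c=H^2_c=0$ and $H^1_c=H^1$, and the pairing is perfect. The Grothendieck--Ogg--Shafarevich formula gives the rank. A sheaf of constant rank on a smooth curve, with no sections of finite support, is a local system.
\end{proof}

\subsection{A quadratic character}\label{kappasec}
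Let $S$ be one of the three schemes
\[
\Gm,\qquad S_0=\Spec k((t)),\qquad S_\infty=\Spec k((1/t)).
\]
Over $\bar k$, each has the mod $2$ cohomology of a circle, generated by the Kummer class of $t$. By Hochschild--Serre, restriction gives isomorphisms
\begin{equation}\label{ends}
H^i(S_0,\Z/2)\xleftarrow{\ \sim\ }H^i(\Gm,\Z/2)\xrightarrow{\ \sim\ }H^i(S_\infty,\Z/2).
\end{equation}
The group $H^1$ is generated by the Kummer classes of $t$ and of $k^\times$.

\emph{The dilation $[a]$ acts trivially on $H^1(S,\Z/2)$}, because $a$ is a square in $k$. To see this, write $q=p^j$ and $\#\ell=\ell_0^s$. Then $a=(\ell_0^*)^s$, where $\ell_0^*=\pm\ell_0\equiv1\pmod4$. Quadratic reciprocity gives
\[
\Big(\frac ap\Big)^j=\Big(\frac p{\ell_0}\Big)^{js}=\Big(\frac q{\ell_0}\Big)^s=1,
\]
the last equality because $q$ is a square in $\ell$.

Suppose that $\cH|_S$ has a spin structure $\mathfrak s$, that is, a lift of its monodromy to the spin group (\S\ref{spinsec}). Then $\iota(\mathfrak s)$ and $[a]^*\mathfrak s$ are two spin structures on $[a]^*\cH|_S$. We define
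\[
\kappa_S=\iota(\mathfrak s)\big/[a]^*\mathfrak s\ \in H^1(S,\Z/2).
\]
Twisting $\mathfrak s$ by a quadratic character $\omega$ multiplies this ratio by $\omega/[a]^*\omega=1$. So $\kappa_S$ does not depend on $\mathfrak s$. In particular, if $\kappa_{\Gm}$ is defined, it restricts to $\kappa_{S_0}$ and to $\kappa_{S_\infty}$.

\subsection{The character near $t=\infty$}\label{infty}
Let $\cK(t)$ be the quadratic character of $\sqrt t$. We use the following case of \cite[2.3.3.1, 2.5.3.1]{Laumon}.

\begin{quote}
\emph{Stationary phase.} Let $\mathcal G$ be a $\overline{\Q}_{\ell_0}$-sheaf on $\A^1_k$, with coordinate $w$, that is tame at infinity and has no sections with finite support. At each closed point $s$ where $\mathcal G$ is not lisse, suppose that the generic stalk modulo the stalk at $s$ is a ramified quadratic character times $u_s^{\deg}$. Then the local system $t\mapsto H^1_c(\A^1_{\bar k},\mathcal G\otimes\cL_\psi(tw))$ restricts on $S_\infty$ to
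\[
\bigoplus_s\Ind_{k(s)}^k\Big(\cL_\psi(w(s)t)\otimes\cK(t)\otimes(\pm u_sG_s)^{\deg}\Big).
\]
Here $G_s$ is the quadratic Gauss sum of $k(s)$, and the induction is from $k(s)((1/t))$ to $k((1/t))$.
\end{quote}

\begin{Lemma}\label{atinfty}
The local system $\cH|_{S_\infty}$ has a spin structure, and $\kappa_{S_\infty}=\cet(X,V)^{\deg}$.
\end{Lemma}

\begin{proof}
The characters $\chi|_{Q_0}$ and $\psi$ have order prime to $\ell_0$, so they lift to characteristic zero. Apply stationary phase to $\mathcal G=g_*\chi$. By Lemma \ref{morse}, this sheaf is unramified at infinity, and its singular points are $g(y)$ and $g(\sigma y)$. At $s=g(y)$ we have $k(s)=k(y)$, and the hypothesis holds with $u_s=\chi(\Frob_y)$; likewise at $g(\sigma y)$. Since $n$ is even, $G_s=\pm q^{n/2}$, which the half twist cancels up to sign. We obtain $\cH|_{S_\infty}=\cW_y\oplus\cW_{\sigma y}$, where
\begin{equation}\label{Wy}
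\cW_y=\Ind_{k(y)}^k\Big(\cL_\psi(g(y)t)\otimes\cK(t)\otimes(\pm\chi(\Frob_y))^{\deg}\Big).
\end{equation}
To justify the return to $\Lambda$, note that for $t\ne0$ the cohomology over $\Lambda$ lies in degree $1$ only. So $\cH|_{S_\infty}$ is the reduction of a lattice. Wild inertia is a pro-$p$ group acting by distinct characters, so it splits this lattice into lines, and the decomposition survives reduction.

Wild inertia acts on $\cW_y$ by the characters $\cL_\psi(g(\bar y)t)$, for the geometric points $\bar y$ of $y$. No product of two of these is trivial, by Lemma \ref{morse}(iii) and the relation $g\circ\sigma=-g$. Hence $\cW_y$ and $\cW_{\sigma y}$ are complementary Lagrangians. By Lemma \ref{spin}(ii), spin structures on $\cH|_{S_\infty}$ correspond to square roots of $\det\cW_y$. As $n$ is even, \eqref{Wy} gives
\[
\det\cW_y=\cL_\psi(ct)\otimes\lambda^{\deg},\qquad c=\mathrm{Tr}_{k(y)/k}\,g(y),\quad\lambda=\pm\chi(\Frob_y).
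\]
Let $\mathfrak s$ be the spin structure given by the square root $\mu=\cL_\psi(ct/2)\otimes(\sqrt\lambda)^{\deg}$.

The map $\iota$ raises characters to the power $\#\ell=\varepsilon a$. Comparing wild characters, we see that $\iota(\cW_y)$ is $[a]^*\cW_y$ if $\varepsilon=1$, and $[a]^*\cW_{\sigma y}$ if $\varepsilon=-1$. Relative to $\iota(\cW_y)$, the spin structure $\iota(\mathfrak s)$ corresponds to $\mu^{\#\ell}$. Exchanging the Lagrangians inverts the square root. So in both cases, $\iota(\mathfrak s)$ corresponds to $\mu^a$ relative to $[a]^*\cW_y$. Therefore
\[
\kappa_{S_\infty}=\mu^a\big/[a]^*\mu=\big(\lambda^{(a-1)/2}\big)^{\deg}.
\]
The sign in $\lambda$ disappears because $(a-1)/2$ is even. Now apply Lemma \ref{point}.
\end{proof}

It follows that \emph{$\cH|_{\Gm}$ has a spin structure}. Indeed, its determinant is a quadratic character that is trivial on $S_\infty$, hence trivial by \eqref{ends}. The obstruction to lifting from the special orthogonal group lies in $H^2(\pi_1(\Gm),\Z/2)$, which injects into $H^2(\Gm,\Z/2)$. It vanishes for the same reason.

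\subsection{The character near $t=0$}\label{zero}

\begin{Lemma}\label{atzero}
We have $\kappa_{S_0}=L^*(X,V)^{\deg}$.
\end{Lemma}

\begin{proof}
Put $M=H^1_c(U_{\bar k},V(\frac12))$. There is an exact sequence
\[
0\to\HH^0(X)\to\HH^0(E)\to M\to\HH^1(X)\to0 .
\]
The pairing on $M$ is pulled back from $\HH^1(X)$, so its radical is $W=\HH^0(E)/\HH^0(X)$. Since $\dim\HH^1(X)=2\dim\HH^0(X)-2e(X)$, we find
\[
\dim M+\dim W=4\deg E-2e(X).
\]

The stalk of $\cH$ at $0$ is $M_\Lambda=M\otimes\Lambda$. By Lemma \ref{lisse}, specialization embeds it isometrically in $\cH|_{S_0}$ as an unramified subsystem, and the dimension count gives $M_\Lambda=W_\Lambda^\perp$. The graded object of the filtration $W_\Lambda\subset M_\Lambda\subset\cH|_{S_0}$ is therefore $H\otimes\Lambda$, where
\[
H=W\oplus\HH^1(X)\oplus W^\vee
\]
is an orthogonal representation of $\Gal_k$ over $\ell$. The map $\iota$ is $1\otimes\phi$ on $M_\Lambda$. By duality it induces $1\otimes\phi$ on all of $H\otimes\Lambda$.

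By Lemma \ref{spin}(i), we may compute $\kappa_{S_0}$ on $H\otimes\Lambda$. The isometry $\barF$ of $H$ has determinant $1$, as $\det\cH|_{S_0}$ is trivial. A lift $\tilde{\Frob}\in\Spin(H\otimes\Lambda)$ of $\barF$ defines an unramified spin structure. The dilation $[a]$ preserves this structure, while $\iota$ replaces $\tilde\Frob$ by $\phi(\tilde\Frob)$. So $\kappa_{S_0}$ is unramified. By Lemmas \ref{spin}(iii) and \ref{parabolic}, its value on Frobenius is
\[
\phi(\tilde\Frob)/\tilde\Frob=\sn(\barF\mid H)=\sn(\barF\mid\HH^1(X))\cdot\det(\barF\mid W).
\]
This equals $L^*(X,V)$, by \eqref{finite} applied to $E$.
\end{proof}

\subsection{End of the argument}
By Lemma \ref{atinfty} and \eqref{ends}, $\kappa_{\Gm}$ is the character $\cet(X,V)^{\deg}$. By Lemma \ref{atzero}, it restricts on $S_0$ to $L^*(X,V)^{\deg}$. So $L^*(X,V)=\cet(X,V)$. This proves Step B, and with it Theorem \ref{main}. \qed

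\appendix

\section{Spinor norms and spin structures}\label{app}

The facts in this appendix are standard. We include proofs because the argument depends on their naturality.

\subsection{Isotropic subspaces}
Let $H$ be a nondegenerate quadratic space over $\ell$. The spinor norm $\sn:\mathrm O(H)\to\ell^\times/2$ is the homomorphism sending the reflection in $v$ to $\langle v,v\rangle$.

\begin{Lemma}\label{parabolic}
If $A\in\mathrm O(H)$ preserves a totally isotropic subspace $W$, then
\[
\sn(A)=\det(A\mid W)\cdot\sn(A\mid W^\perp/W).
\]
\end{Lemma}

\begin{proof}
Both sides are characters of the stabilizer of $W$. This stabilizer is the semidirect product of a unipotent group with $\GL(W)\times\mathrm O(W^\perp/W)$. The two characters agree on the last factor, and both kill unipotent elements, which have odd order. It remains to treat diagonal elements of $\GL(W)$, and so $\mathrm{diag}(u,u^{-1})$ on a hyperbolic plane with isotropic basis $v,v'$. That element is a product of the reflections in $v-v'$ and $v-uv'$, so it has spinor norm $u$.
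\end{proof}

\subsection{Spin structures}\label{spinsec}
For a nondegenerate quadratic space $H$ over $\Lambda$, let $\Spin(H)$ be the group of elements $\pm v_1\cdots v_{2m}$ of the Clifford algebra, with $v_i^2=\langle v_i,v_i\rangle=1$. It is a central extension of $\mathrm{SO}(H)$ by $\{\pm1\}$.

A \emph{spin structure} on an orthogonal $\Lambda$-local system $\cH$ over a connected scheme $S$ is a continuous lift $\pi_1(S,\bar s)\to\Spin(\cH_{\bar s})$ of its monodromy. The set of spin structures is canonically independent of $\bar s$. If it is nonempty, it is a torsor under $H^1(S,\Z/2)$. Spin structures can be pulled back. They can also be transported along $\phi$-semilinear isometries, meaning semilinear bijections $\iota$ with $\langle\iota v,\iota w\rangle=\phi\langle v,w\rangle$, since these induce ring isomorphisms of Clifford algebras. Below, \emph{natural} means compatible with twisting, pullback and transport.

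\begin{Lemma}\label{spin}
\
\begin{itemize}
\item[(i)] Let $\cW\subset\cH$ be a totally isotropic subsystem. Spin structures on $\cH$ correspond naturally to spin structures on $\gr\cH=\cW\oplus\cW^\perp/\cW\oplus\cH/\cW^\perp$.
\item[(ii)] Let $\cH=\cW\oplus\cW'$ with $\cW,\cW'$ nonzero Lagrangian subsystems. Spin structures on $\cH$ correspond naturally to characters $\mu$ with $\mu^2=\det\cW$. Exchanging $\cW$ and $\cW'$ replaces $\mu$ by $\mu^{-1}$.
\item[(iii)] Let $H$ be a quadratic space over $\ell$, and let $\tilde A\in\Spin(H\otimes\Lambda)$ lift $A\in\mathrm{SO}(H)$. Then $\phi(\tilde A)/\tilde A=\sn(A)$.
\end{itemize}
\end{Lemma}

\begin{proof}
For (i) and (ii) we work with the stalks $H$, $W$, $W'$.

(i) Let $R$ be the group of isometries that preserve $W$ and act trivially on $\gr H$. It is a union of finite groups of odd order, so it lifts uniquely to $\Spin(H)$. Choose an isometry $H\simeq\gr H$ splitting the filtration. It identifies the stabilizer of $W$ in $\Spin(H)$ with $R\rtimes\tilde L$, where $\tilde L\subset\Spin(\gr H)$ is the stabilizer of the grading. The projection to $\tilde L$ lifts $A\mapsto\gr A$ and is the identity on $\{\pm1\}$. It does not depend on the splitting, because two splittings differ by an element of $R$. Composition with this projection is the required bijection.

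(ii) The preimage of $\GL(W)$ in $\Spin(H)$ is the connected algebraic group $\{(A,\mu):\mu^2=\det A\}$. One sees this from its action on the spin module $\bigwedge W\otimes(\det W)^{-1/2}$. The character $\mu$ is the only algebraic square root of $\det W$ on this group, so it is natural. The last claim follows from $\det W'=(\det W)^{-1}$.

(iii) Write $A$ as a product of reflections in vectors $v_1,\dots,v_{2m}\in H$. Then $\tilde A=\pm v_1\cdots v_{2m}/\sqrt u$ with $u=\prod\langle v_i,v_i\rangle$. This is fixed by $\phi$ exactly when $u$ is a square in $\ell$.
\end{proof}

\end{document}
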